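\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\se}{\mathrm{SE}(2)}
\newcommand{\eps}{\epsilon}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ued}{u^{\eps}_{\delta}}
\newcommand{\uedR}{u^{\eps,R}_{\delta}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\tr}{tr}
\title{A short proof of uniqueness and approximation for mean curvature flow\\
in step 2 Carnot groups and in $\se$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

A hypersurface flows by mean curvature when its normal velocity and its mean
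curvature agree at every point. Singularities may appear in finite time. The level
set method of Evans--Spruck \cite{ES} and Chen--Giga--Goto \cite{CGG} continues the
motion past them, by viewing the surfaces as level sets of a viscosity solution of
a degenerate parabolic equation. The method rests on a comparison principle.

We study this problem in a group $G$ which is a Carnot group of step 2 or the group
$\se=\R^2\times S^1$, used in models of the visual cortex \cite{CS}. Fix a
left-invariant frame $X_1,\dots,X_n$ whose first $m$ fields are horizontal. In a
Carnot group these span the first layer, and the others span the second. In $\se$
we have $m=2$ and
\[
X_1=\cos\theta\,\partial_x+\sin\theta\,\partial_y,\qquad X_2=\partial_\theta,\qquad
X_3=-\sin\theta\,\partial_x+\cos\theta\,\partial_y .
\]
With $\nabla_0=(X_1,\dots,X_m)$, the level set equation is
\begin{equation}\label{mcf}
\partial_tu=\sum_{i,j=1}^m\Big(\delta_{ij}-\frac{X_iu\,X_ju}{|\nabla_0u|^2}\Big)X_iX_ju
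\qquad\text{in }G\times(0,\infty).
\end{equation}
It is singular at the \emph{characteristic points}, where $\nabla_0u=0$.

Existence was studied in \cite{CC,DDR,CFSS}; see \cite{BFF,CNP} for recent work on
mean-convex and flat flows. Capogna and Citti \cite{CC} obtained comparison for
special initial data and for graphs. Ferrari, Liu and Manfredi \cite{FLM} obtained
it for axisymmetric solutions in the Heisenberg group (see also \cite{O}). The work
closest to ours is that of Baspinar and Citti \cite{BC}. They assume no symmetry,
but use a narrower notion of solution, which imposes the heat equation at
characteristic points. We use the standard notion of \cite{CC}
(Definition~\ref{def}), which includes theirs, and prove the following.

\begin{corollary}\label{comparison}
Let $u$ be a continuous subsolution and $w$ a continuous supersolution of
\eqref{mcf}, each equal to a constant outside a compact subset of $G$. If $u\le w$
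at $t=0$, then $u\le w$ at all times.
\end{corollary}

In \cite{BC} comparison is deduced from an approximation theorem. For
$0<\eps,\delta<1$ let $X_{i\delta}=X_i$ if $i\le m$, $X_{i\delta}=\delta X_i$ if
$i>m$, and $\nabla_\delta=(X_{1\delta},\dots,X_{n\delta})$. The regularized equation is
\begin{equation}\label{reg}
\partial_tu=\sum_{i,j=1}^n\Big(\delta_{ij}
-\frac{X_{i\delta}u\,X_{j\delta}u}{|\nabla_\delta u|^2+\eps^2}\Big)X_{i\delta}X_{j\delta}u .
\end{equation}
As in \cite[Theorem 1.1]{BC}, we are given a classical solution $\ued$ of
\eqref{reg} on $G$ with initial datum $u_0$. It is the limit, as $R\to\infty$, of
classical solutions $\uedR$ on the balls $B(0,R)$ with the same datum and zero
lateral values. Our main result is:

\begin{theorem}\label{main}
Let $v$ be a continuous viscosity solution of \eqref{mcf} with $v(\cdot,0)=u_0$,
vanishing outside a compact subset of $G$. Let $0<T<\infty$ and
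\[
E(\eps,\delta)=\sup_{G\times[0,T]}|v-\ued| .
\]
Then $E(\eps,\delta)\to0$ as $(\eps,\delta)\to(0,0)$. If $u_0$ is Lipschitz in the
Euclidean sense, there is $M=M(u_0,T)$ such that
\begin{equation}\label{rate}
E(\eps,\delta)\le\frac{M}{|\log\max(\eps,\delta)|}\qquad\text{for all }0<\eps,\delta<1 .
\end{equation}
\end{theorem}

Thus every such solution is the vanishing viscosity limit, and no relation between
$\eps$ and $\delta$ is needed. This gives the convergence, comparison and uniqueness
results of \cite{BC} for a larger class of solutions.

On one point we fall short of the printed statement. Theorem 1.1 of \cite{BC} asserts
that $E(\eps,\delta(\eps))\le M\eps^\alpha$ for every $\alpha>0$, and \emph{we do not
prove this power rate}. The next result explains why it has to be replaced.

\begin{theorem}\label{sharp}
\textup{(a)} In $\se$ there is a smooth compactly supported solution $v$ of
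\eqref{mcf} for which
\[
E(\eps,\delta)\ge\frac{\min(T,1/12)}{80\,|\log\eps|}
\qquad\text{for all }0<\eps\le\tfrac12,\ 0<\delta<1 .
\]
\textup{(b)} In any of our groups, let $v\ge0$ be any continuous function vanishing
outside a compact subset of $G$, with $u_0=v(\cdot,0)\not\equiv0$. Then there is
$c>0$ such that $E(\eps,\delta)\ge c\,\eps$ for all $0<\eps,\delta<1$.
\end{theorem}

By (a), no power rate holds for standard viscosity solutions, and \eqref{rate} is
sharp in $\se$ for $\delta=\eps^\sigma$, the choice made in \cite{BC}. The function in
(a) is not a solution in the narrower sense of \cite{BC}. Part (b), however, does not
depend on the notion of solution. It shows that the printed statement can be true
only if the narrower class has no compactly supported nonnegative member other than
zero. We do not know whether it has one. The argument of \cite{BC} also assumes $u_0$
Lipschitz, and concerns only exponents $\alpha<1/2$. It uses the Lipschitz constant
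of $u_0$ for a distance that degenerates as $\delta\to0$, and the rescaling invoked
to remove this dependence does not preserve the equation.

Like Deckelnick \cite{D} and \cite{BC}, we compare $v$ with the regularized solution
by doubling the variables. The known obstacle \cite{FLM} is that a left-invariant
penalization has different horizontal gradients at the two points. We make no attempt
to bring them close. The two gradients are related by a Cayley transform, and if the
test directions are rotated by the same transform, the troublesome second order terms
cancel exactly; see \eqref{cancel}. Characteristic points are handled by flattening
the penalization slowly, over many scales. The rotation plays the part of parallel
transport in Riemannian comparison proofs \cite{I,AJM}, and the slow cutoff is in the
spirit of Yamada and Watanabe \cite{YW}. The proof has one small parameter and needs
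no barriers or decay estimates. Its only substantial outside ingredient is the
theorem on sums.

Section~\ref{s2} fixes the definitions. Section~\ref{s3} proves Theorem~\ref{sharp}.
Section~\ref{s4}, which is independent of Section~\ref{s3}, proves
Theorem~\ref{main} and Corollary~\ref{comparison}.

\section{Definitions and preliminary results}\label{s2}

\subsection{Viscosity solutions}

The frame identifies the Lie algebra with $\R^n=\R^m\times\R^{n-m}$, and vectors of
$\R^m$ are called horizontal. Put $\nabla u=(X_iu)_{i\le n}$ and
$\nabla^2u=\frac12(X_iX_ju+X_jX_iu)_{i,j\le n}$.

Let $P\in\R^n$ have horizontal part $p$. If $p\ne0$, let $\Pi_p$ be the orthogonal
projection of $\R^n$ onto $\{\sigma\in\R^m:\sigma\perp p\}$. Each equation has a set
$\cA(P)$ of $n\times n$ coefficient matrices. For \eqref{mcf},
\[
\cA(P)=\{\Pi_p\}\ \text{ if }p\ne0,\qquad
\cA(P)=\{\operatorname{diag}(I_m-\nu\otimes\nu,\,0):\nu\in\R^m,\ |\nu|\le1\}\ \text{ if }p=0 .
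\]
For \eqref{reg}, $\cA(P)$ consists of the single matrix
\[
D\Big(I-\frac{DP\otimes DP}{|DP|^2+\eps^2}\Big)D,\qquad
D=\operatorname{diag}(I_m,\delta I_{n-m}).
\]

\begin{definition}\label{def}
A continuous function $u$ is a subsolution if, whenever $\varphi$ is $C^2$ and
$u-\varphi$ has a local maximum, at that point
$\partial_t\varphi\le\tr(A\nabla^2\varphi)$ for some $A\in\cA(\nabla\varphi)$.
Supersolutions are defined with minima and the reverse inequality. A viscosity
solution is a function with both properties.
\end{definition}

Definition 2 of \cite{BC} requires these inequalities with $\nu=0$ where the
horizontal gradient vanishes. Its solutions are therefore solutions in our sense.
Classical solutions of \eqref{reg} are viscosity solutions of \eqref{reg}. Left
translations and addition of constants preserve solutions.

\begin{lemma}\label{coeff}
Let $A\in\cA(P)$, and set $\eps=\delta=0$ in the case of \eqref{mcf}. Then
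$0\le A\le I$, and the entries of $A$ outside the horizontal block have modulus at
most $\delta$. If $p\neq0$, then
\[
A-\Pi_p\ge0,\qquad \tr(A-\Pi_p)\le n\delta^2+\frac{\eps^2+\delta^2|P|^2}{|p|^2}.
\]
\end{lemma}

\begin{proof}
The first two claims are read off the formulas. The symmetric matrix $A\ge0$ is the
identity on the range of $\Pi_p$, so $A\ge\Pi_p$. Finally $\tr\Pi_p=m-1$ and
$\tr A\le m+n\delta^2-|p|^2/(|DP|^2+\eps^2)$.
\end{proof}

\subsection{The theorem on sums}

For a function $f(\xi,\eta)$ and $\sigma,\tau\in\R^n$, let $\dot f(\sigma,\tau)$ and
$\ddot f(\sigma,\tau)$ denote the first two derivatives at $s=0$ of
\[
s\mapsto f\big(\xi\exp(s\sigma),\,\eta\exp(s\tau)\big).
\]
We use \cite[Theorem 8.3]{CIL} in the following form.

\begin{theorem}\label{sums}
Let $\psi$ and $g$ be smooth, and let $u(\xi,t)-w(\eta,t)-\psi(\xi,\eta)-g(t)$ have a
local maximum at $(\hat\xi,\hat\eta,\hat t)$. Suppose that $u$ is a subsolution near
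$(\hat\xi,\hat t)$ and $w$ a supersolution near $(\hat\eta,\hat t)$, each of
\eqref{mcf} or \eqref{reg}, with coefficient sets $\cA$ and $\cA'$. Then for every
$\kappa>0$ there are symmetric matrices $H,Y$ and $A\in\cA(\nabla^\xi\psi)$,
$A'\in\cA'(-\nabla^\eta\psi)$ such that
\begin{gather}
g'(\hat t)\le\tr(AH)-\tr(A'Y),\label{sum1}\\
\langle H\sigma,\sigma\rangle-\langle Y\tau,\tau\rangle
\le\ddot\psi(\sigma,\tau)+\kappa(|\sigma|^2+|\tau|^2)\qquad(\sigma,\tau\in\R^n).\label{sum2}
\end{gather}
\end{theorem}

This is the Euclidean theorem read in the charts $y\mapsto\hat\xi\exp y$ and
$y\mapsto\hat\eta\exp y$, at whose centers the Euclidean gradient and Hessian are
$\nabla$ and $\nabla^2$. The one-sided bounds on time derivatives assumed in
\cite{CIL} follow from the equations. The inequalities of Definition~\ref{def} pass
to limits of jets because $\cA$ is bounded and has closed graph.

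\section{Asymptotic behavior of the approximation error}\label{s3}

Both parts of Theorem~\ref{sharp} come from smooth strict subsolutions of
\eqref{reg}. We write $E=E(\eps,\delta)$ and denote the right side of \eqref{reg} by
$F[u]$.

\subsection{A logarithmic lower bound}

\begin{proof}[Proof of Theorem~\ref{sharp}\,\textup{(a)}]
Let $\varrho=(x^2+y^2)/2$ and $v=u_0=f(\varrho)$, where $f\in C_c^\infty(\R)$ and
$f(\varrho)=\varrho+(\varrho-2)^2$ on $[0,5]$. Since $v$ is independent of $\theta$ and
$t$, at a local maximum of $v-\varphi$ we have $\partial_t\varphi=X_2\varphi=0$ and
$X_2^2\varphi\ge0$. The matrix $\operatorname{diag}(0,1,0)$ lies in
$\cA(\nabla\varphi)$ whether or not $X_1\varphi=0$. So $v$ is a subsolution of
\eqref{mcf}, and likewise a supersolution.

Put $s=x\cos\theta+y\sin\theta$ and $z=-x\sin\theta+y\cos\theta$. On functions of
$(s,z)$ we have $X_1=\partial_s$, $X_2=z\partial_s-s\partial_z$, $X_3=\partial_z$. On
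the compact set $N=\{|s|\le\frac12,\ 1\le z\le3\}\subset\se$ define
\[
b=\frac{s^2+z^2}{2}-\int_0^s r\,l(r)\,dr,\qquad
l(s)=\lambda\log\frac1{s^2+\eps^2},\qquad \lambda=\frac1{40|\log\eps|}<\frac18 .
\]
Here $\lambda\log2\le l\le\frac1{20}$. Let $k=1-l$ and
$j=2\lambda s^2/(s^2+\eps^2)$. Then $\nabla b=(ks,-lsz,z)$, and the quadratic form of
$\nabla^2b$ is
\[
\cH(c_1,c_2,c_3)=(k+j)c_s^2+c_z^2+c_2(ks\,c_z-z\,c_s),\qquad
c_s=c_1+c_2z,\quad c_z=c_3-c_2s .
\]
For $a\in\R^3$, the matrix $|a|^2I-a\otimes a$ is the sum of the tensor squares of
$(-a_2,a_1,0)$, $(a_3,0,-a_1)$ and $(0,a_3,-a_2)$. Taking $a=\nabla_\delta b$ gives
\begin{align*}
(|\nabla_\delta b|^2+\eps^2)F[b]
&=\eps^2\sum_iX_{i\delta}^2b+\cH(lsz,ks,0)+\delta^2\big(\cH(z,0,-ks)+\cH(0,z,lsz)\big)\\
&=\eps^2\big(k+j+(j-l)z^2+ls^2+\delta^2\big)+js^2z^2+k^2ls^4\\
&\qquad+\delta^2\big((k+j)z^2+k^2s^2+(j-l)z^4\big).
\end{align*}
On $N$ we have $k-lz^2\ge\frac12$ and $js^2z^2\ge2\lambda(s^2-\eps^2)$. The right side
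is therefore at least
\[
\tfrac12\eps^2+2\lambda(s^2-\eps^2)+\tfrac12\delta^2z^2\ge2\lambda(\eps^2+s^2+\delta^2z^2).
\]
Since $k^2+l^2z^2\le1$, also $|\nabla_\delta b|^2\le s^2+\delta^2z^2$. Hence
$F[b]\ge2\lambda$ on $N$.

The difference $v-b=(\varrho-2)^2+\int_0^srl(r)\,dr$ is nonnegative on $N$, at least
$\lambda/12$ on $\partial N$, and zero at $(s,z)=(0,2)$. Let $t_1=\min(T,1/12)$. The
function $b+\lambda t-E$ is a strict subsolution of \eqref{reg}, and on the parabolic
boundary of $N\times[0,t_1]$ it is at most $v-E\le\ued$. By the classical maximum
principle it stays below $\ued\le v+E$. At $(s,z,t)=(0,2,t_1)$ this says
$\lambda t_1\le2E$.
\end{proof}

\begin{remark}
At $(s,z)=(0,2)$ this solution has $\nabla_0v=0$, $\partial_tv=0$ and
$X_1^2v+X_2^2v=1$. So the vanishing viscosity limit need not satisfy Definition 2 of
\cite{BC}. By Corollary~\ref{comparison}, this smooth datum has no compactly supported
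solution in that sense.
\end{remark}

\subsection{A lower bound for nonnegative data}

\begin{proof}[Proof of Theorem~\ref{sharp}\,\textup{(b)}]
Let $Z$ be the zero set of $v$ in $G\times[0,T]$, and pick $(\xi_1,t_1)\notin Z$ with
$0<t_1<T$. On a tube around the integral line of $X_1$ through $\xi_1$, take
coordinates $(s,y)$ centered at $\xi_1$, with $s\in\R$ and $X_1=\partial_s$. This line
leaves the support of $v$. So the minimum over $Z$ of
$\rho=s^2+\Lambda(|y|^2+(t-t_1)^2)$ is bounded independently of $\Lambda$. For large
$\Lambda$ it is attained at a point $z_0$ with $0<t<T$, and there $s\ne0$ because
$v>0$ near $(\xi_1,t_1)$. Writing $z=(s,y,t)$, set
$\varphi=\rho(z_0)-\rho-|z-z_0|^2$. Then $\varphi(z_0)=0$, $\varphi<0$ on
$Z\setminus\{z_0\}$, and $X_1\varphi\ne0$ on a small closed ball $N$ about $z_0$.

Let $b=c_0(\ee^{k\varphi}-1)$ with $c_0>0$. For $k$ large,
$\partial_tb<\sum a_{ij}X_{i\delta}X_{j\delta}b$ on $N$ for all $\delta\le1$ and all
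symmetric matrices with $\frac12I\le(a_{ij})\le I$. Since $v>0$ on the compact set
$\partial N\cap\{\varphi\ge0\}$, we can take $c_0$ so small that
$c_1=\min_{\partial N}(v-b)>0$ and $|\nabla b|\le1$ on $N$. Then $\eps b$ is a strict
subsolution of \eqref{reg}, so $\ued-\eps b$ attains its minimum over $N$ on
$\partial N$. There $v-\eps b\ge\eps(v-b)\ge c_1\eps$. Therefore
$E\ge(\ued-\eps b)(z_0)\ge c_1\eps-E$.
\end{proof}

\section{Viscosity solutions as vanishing viscosity limits}\label{s4}

In this section $C$ and the constants in $O(\cdot)$ depend only on $G$ and its frame.

We first define an increment $e=e(\xi,\eta)=(h,\zeta)\in\R^m\times\R^{n-m}$. In a
Carnot group it is given by $\xi=\eta\exp e$. In $\se$ we take the increments of
\cite{BC} in a slightly modified form, and we do not freeze the mean angle. Choose
representatives with $|\theta_\xi-\theta_\eta|\le\pi$, put
$\theta_0=(\theta_\xi+\theta_\eta)/2$, and set $h_2=\theta_\xi-\theta_\eta$ and
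\[
h_1=(x_\xi-x_\eta)\cos\theta_0+(y_\xi-y_\eta)\sin\theta_0,\qquad
\zeta=-(x_\xi-x_\eta)\sin\theta_0+(y_\xi-y_\eta)\cos\theta_0 .
\]
In both cases $|e|$ is symmetric, and for $|e|\le1$ the increment is a smooth function
of $\eta^{-1}\xi$. Its left-invariant derivatives are therefore bounded on this set.

\begin{lemma}\label{incr}
If $|e|\le1$ and $\sigma,\tau$ are horizontal with $|\sigma|,|\tau|\le1$, then
\[
\dot h=\sigma-\tau+O(|e|),\quad \dot\zeta=\tfrac12[h,\sigma+\tau]+O(|h|^3),\quad
\ddot h=O(|e|),\quad \ddot\zeta=[\sigma,\tau]+O(|e|).
\]
In a Carnot group all four remainders vanish.
\end{lemma}

\begin{proof}
In a Carnot group the Baker--Campbell--Hausdorff formula gives
\[
e(s)=e+s(\sigma-\tau)+\tfrac s2[h,\sigma+\tau]+\tfrac{s^2}2[\sigma,\tau].
\]
In $\se$ the bracket is $[\sigma,\tau]=\sigma_2\tau_1-\sigma_1\tau_2$, and along the
curve we have $\dot h_2=\sigma_2-\tau_2$ and
\[
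\dot h_1=(\sigma_1-\tau_1)\cos\tfrac{h_2}2+\tfrac12(\sigma_2+\tau_2)\zeta,\qquad
\dot\zeta=(\sigma_1+\tau_1)\sin\tfrac{h_2}2-\tfrac12(\sigma_2+\tau_2)h_1 .
\]
Differentiating again gives $\ddot h=O(|e|)$ and
$\ddot\zeta=\frac12[\sigma-\tau,\sigma+\tau]+O(|e|)=[\sigma,\tau]+O(|e|)$.
\end{proof}

Fix $0<\kappa<1$. Take a smooth function $\vartheta$ with $\vartheta=0$ on
$(-\infty,0]$, $\vartheta=1$ on $[1,\infty)$ and $0\le\vartheta'\le2$. Define
$\chi:[0,\infty)\to[0,1]$ by
\[
\frac{\chi(r)}{\kappa+\chi(r)}=\frac{\vartheta\big(1+\kappa\log(r/\kappa)\big)}{1+\kappa}.
\]
Then $\chi$ is smooth, and this relation and its derivative give
\begin{equation}\label{chi}
\chi=0\text{ on }[0,\kappa\ee^{-1/\kappa}],\qquad \chi=1\text{ on }[\kappa,\infty),\qquad
0\le r\chi'(r)\le2(\kappa+\chi(r))^2 .
\end{equation}
Our penalization is
\[
\psi(\xi,\eta)=\frac1\kappa\Big(\int_0^{|h|}r\chi(r)\,dr+\frac{|\zeta|^2}{2}\Big),\qquad |e|\le1 .
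\]
It is smooth, nonnegative and zero on the diagonal, and
$2\kappa\psi\ge|e|^2-\kappa^2$. Its first and second left-invariant derivatives are
bounded by $C/\kappa$. Set
\[
p=\nabla_0^\xi\psi,\qquad q=-\nabla_0^\eta\psi,\qquad \cE=\kappa+|e|^2/\kappa .
\]

\begin{lemma}\label{key}
There is $r_0\in(0,1]$, independent of $\kappa$, such that the following holds when
$|e|\le r_0$.
\begin{itemize}
\item[(i)] If $\chi(|h|)\le\kappa^2$, then $\ddot\psi(\sigma,0)\le C\cE$ and
$\ddot\psi(0,\sigma)\le C\cE$ for all unit vectors $\sigma\in\R^m$.
\item[(ii)] If $\chi(|h|)>\kappa^2$, then $|p|,|q|\ge\frac12\kappa^2\ee^{-1/\kappa}$.
Moreover there is an orthogonal map $U$ of $\R^m$, sending $p/|p|$ to $q/|q|$, such
that $\ddot\psi(\sigma,U\sigma)\le C\cE$ for all unit vectors $\sigma\in\R^m$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\chi=\chi(|h|)$. Define a skew-symmetric $m\times m$ matrix $B$ by
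$\langle B\sigma,\tau\rangle=\frac12\langle\zeta,[\sigma,\tau]\rangle$, so that
$\|B\|\le C|e|$. For horizontal $\sigma,\tau$ of length at most one,
Lemma~\ref{incr} and \eqref{chi} give
\begin{align}
\kappa\dot\psi&=\chi\langle h,\dot h\rangle+\langle\zeta,\dot\zeta\rangle,\label{d1}\\
\kappa\ddot\psi&\le(\chi+|h|\chi')|\dot h|^2+\chi\langle h,\ddot h\rangle
+|\dot\zeta|^2+\langle\zeta,\ddot\zeta\rangle\notag\\
&\le\chi|\dot h|^2+2\langle B\sigma,\tau\rangle+2(\kappa+\chi)^2|\dot h|^2+C|e|^2 .\label{d2}
\end{align}
Since $|\dot h|\le C$, part (i) follows from \eqref{d2}.

In case (ii) we have $|h|>\kappa\ee^{-1/\kappa}$. The vectors
\[
p_0=(\chi I+B)h,\qquad q_0=(\chi I-B)h
\]
both have length $(\chi^2|h|^2+|Bh|^2)^{1/2}\ge\kappa^3\ee^{-1/\kappa}$. In a Carnot
group, \eqref{d1} gives $\kappa p=p_0$ and $\kappa q=q_0$. In $\se$ these identities
hold up to errors of size
\[
C(\chi|h||e|+|\zeta||h|^3)\le C|e||p_0|,
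\]
because $|Bh|=\frac12|\zeta||h|$ there. The lower bounds on $|p|$ and $|q|$ follow if
$r_0$ is small.

The Cayley transform $U_0=(\chi I-B)(\chi I+B)^{-1}$ is orthogonal and sends $p_0$ to
$q_0$. In a Carnot group take $U=U_0$. In $\se$ the unit vectors $U_0p/|p|$ and
$q/|q|$ differ by $O(|e|)$, and we let $U$ be $U_0$ followed by the plane rotation
taking the first to the second. In both cases $\|U-U_0\|\le C|e|$.

Let $\tau_0=U_0\sigma$. By the definition of $U_0$,
\[
\chi(\sigma-\tau_0)=B(\sigma+\tau_0).
\]
Taking the norm, and then the scalar product with $\sigma-\tau_0$, we obtain
\begin{equation}\label{cancel}
\chi|\sigma-\tau_0|\le C|e|,\qquad
\chi|\sigma-\tau_0|^2+2\langle B\sigma,\tau_0\rangle=0 .
\end{equation}
For $\tau=U\sigma$ we have $\tau=\tau_0+O(|e|)$ and $\dot h=\sigma-\tau_0+O(|e|)$. So
\eqref{cancel} yields
\[
\chi|\dot h|^2+2\langle B\sigma,\tau\rangle\le C|e|^2,\qquad
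(\kappa+\chi)|\dot h|\le C(\kappa+|e|).
\]
Inserting these in \eqref{d2} proves (ii).
\end{proof}

Let $v$ be continuous on $G\times[0,T]$ and constant outside a compact subset of $G$.
Define
\[
\omega(r)=\sup\{|v(\xi,t)-v(\eta,t)|:|e(\xi,\eta)|\le r,\ t\le T\},\qquad
d=\sup\{r\ge0:r^2\le\kappa^2+2\kappa\omega(r)\}.
\]
The function $\omega$ is bounded and nondecreasing, with $\omega(0+)=0$. Hence
\begin{equation}\label{d}
d^2\le\kappa^2+2\kappa\omega(d),\qquad\text{and}\qquad d\to0,\ \ \omega(d)\to0\ \text{ as }\kappa\to0 .
\end{equation}
The next estimate contains both the comparison principle and the approximation theorem.

\begin{lemma}\label{est}
Let $\Omega\subset G$ be open. Let $u,w$ be continuous on $G\times[0,T]$, each constant
outside a compact subset of $G$, with $u\le w$ outside $\Omega\times(0,T]$. Suppose that
$u$ is a subsolution and $w$ a supersolution, where
\begin{itemize}
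\item for one of them, called $v$, the equation is \eqref{mcf} in $G\times(0,T)$;
\item for the other, the equation is \eqref{mcf}, or \eqref{reg} with
$\eps,\delta\le\ee^{-6/\kappa}$, in $\Omega\times(0,T)$.
\end{itemize}
If $d<r_0$, then $u-w\le C(1+T)(\kappa+\omega(d))$ on $G\times[0,T]$.
\end{lemma}

\begin{proof}
We may assume $v=u$, since otherwise we can replace $(u,w)$ by $(-w,-u)$. For
$\beta,\gamma>0$ consider
\[
\Phi(\xi,\eta,t)=u(\xi,t)-w(\eta,t)-\psi(\xi,\eta)-\gamma t-\frac{\beta}{T-t},
\qquad |e|\le r_0,\quad 0\le t<T .
\]
Suppose that $\sup\Phi>\omega(d)$. The constant values of $u$ and $w$ at infinity are
ordered, so $\Phi<0$ outside a compact set and the supremum is attained at some
$(\xi,\eta,t)$. From $\Phi(\xi,\eta,t)\ge\Phi(\eta,\eta,t)$ we get
$\psi\le\omega(|e|)$, and hence $|e|\le d<r_0$. Moreover
$(u-w)(\eta,t)\ge\Phi(\xi,\eta,t)-\omega(d)>0$, so $(\eta,t)\in\Omega\times(0,T)$.
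Theorem~\ref{sums} now gives \eqref{sum2} and
\[
\gamma\le\tr(AH)-\tr(A'Y).
\]
We claim that the right side is at most $C\cE$. We will use that
$\ee^{-1/\kappa}\le\kappa$.

In case (i) of Lemma~\ref{key}, let $Z$ be the matrix of the form
$\ddot\psi(\sigma,0)+\kappa|\sigma|^2$ on $\R^n$. Then $H\le Z$ and
$\|Z\|\le C/\kappa$, and the horizontal block of $Z$ is at most $C\cE I_m$. By
Lemma~\ref{coeff},
\[
\tr(AH)\le\tr(AZ)\le C\cE+C\ee^{-6/\kappa}/\kappa\le C\cE .
\]
The same argument with $\ddot\psi(0,\sigma)$ bounds $-\tr(A'Y)$.

In case (ii), Lemma~\ref{coeff} shows that $A-\Pi_p$ and $A'-\Pi_q$ are nonnegative,
with traces at most $C\kappa^{-6}\ee^{-10/\kappa}\le C\kappa^4$. By \eqref{sum2}, both
$H$ and $-Y$ are at most $(C/\kappa)I$. Let $\sigma_1,\dots,\sigma_{m-1}$ be an
orthonormal basis of $p^\perp\subset\R^m$. Then the $U\sigma_i$ form an orthonormal
basis of $q^\perp$, and \eqref{sum2} with Lemma~\ref{key} gives
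\[
\tr(AH)-\tr(A'Y)\le\sum_{i=1}^{m-1}\big(\langle H\sigma_i,\sigma_i\rangle
-\langle YU\sigma_i,U\sigma_i\rangle\big)+C\kappa^3\le C\cE .
\]
This proves the claim.

By \eqref{d}, $\cE\le2(\kappa+\omega(d))$. So $\gamma\le C_0(\kappa+\omega(d))$, with
$C_0$ depending only on $G$ and its frame. For $\gamma=2C_0(\kappa+\omega(d))$ this is
impossible, and therefore $\Phi\le\omega(d)$. Take $\xi=\eta$ and let $\beta\to0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{comparison}]
Apply Lemma~\ref{est} with $\Omega=G$ and any $T$, and let $\kappa\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $v$ vanish outside the compact set $K$. Take $\Omega=B(0,R)\supset K$ and extend
$\uedR$ by zero, so that it equals $v$ outside $\Omega\times(0,T]$. Apply
Lemma~\ref{est} to the pairs $(v,\uedR)$ and $(\uedR,v)$, and let $R\to\infty$. For all
small $\kappa$ we obtain
\begin{equation}\label{final}
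E(\eps,\delta)\le C(1+T)(\kappa+\omega(d))\qquad\text{whenever }\eps,\delta\le\ee^{-6/\kappa}.
\end{equation}
By \eqref{d}, this proves the convergence.

Now let $u_0$ be Lipschitz. As in \cite{CC}, we use left invariance to propagate this
regularity. Corollary~\ref{comparison}, applied to $v$ and its left translates plus
constants, gives
\[
|v(g\eta,t)-v(\eta,t)|\le\sup_G|u_0(g\,\cdot)-u_0|\qquad(g,\eta\in G).
\]
Suppose that $|e(\xi,\eta)|\le1$ and that $\xi$ or $\eta$ lies in $K$, and take
$g=\xi\eta^{-1}$. The point $gz$ depends smoothly on $(\eta,e,z)$ and equals $z$ when
$e=0$. So $g$ moves the points of $K\cup g^{-1}K$ by a Euclidean distance at most
$C_K|e|$. As $\omega$ is bounded, it follows that $\omega(r)\le Lr$ for all $r$ and some
$L$. Since $u_0$ determines $v$, we may take $L=L(u_0,T)$. By \eqref{d} we get
$d\le(1+2L)\kappa$.

Choose $\kappa=6/|\log\max(\eps,\delta)|$. If $(1+2L)\kappa<r_0$, then \eqref{final}
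gives \eqref{rate}. Otherwise $|\log\max(\eps,\delta)|\le6(1+2L)/r_0$, and \eqref{rate}
follows from the maximum principle bound $E\le2\|u_0\|_\infty$.
\end{proof}

\end{document}
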